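\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Fl}{\mathcal F}
\newcommand{\Or}{\mathcal O}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{If a Minkowski billiard in dimension at least three has caustics near the boundary, it is the standard billiard in an ellipsoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Consider the billiard in a smooth strongly convex body in $\R^n$, $n\ge3$, whose reflection law is given by a smooth strongly convex norm, reversible or not. We prove that if convex caustics come arbitrarily close to the boundary, then the norm is Euclidean and the body is an ellipsoid. In particular, Birkhoff's Conjecture holds for Minkowski billiards in every dimension $n\ge3$. The local version of this statement is false, and we show that the local exceptions are governed by a biquadratic form.
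\end{abstract}

\section{Introduction}

Billiards in normed spaces go back to E.~Gutkin and S.~Tabachnikov \cite{GT}; irreversible norms were included in \cite{AO}. Their closed trajectories compute symplectic capacities, which ties them to the conjectures of Mahler and Viterbo \cite{AKO,HKO}. One would like to know which features of the Euclidean billiard survive a change of the norm. A.~Glutsyuk \cite{Glu24}, and then A.~Glutsyuk and V.~Matveev \cite{GM}, showed that the linearity of the reflection law does not: it characterises Euclidean norms. The present paper deals with a dynamical feature, the existence of caustics.

In the Euclidean plane, every smooth table of positive curvature has caustics accumulating to the boundary \cite{Laz}. Birkhoff's Conjecture says that they fill a neighbourhood of the boundary only for ellipses; see \cite{KS,BM}, and \cite{OAI} for a recently announced proof. A version for planar Minkowski billiards is Question~2 in \cite{Open}.

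For $n\ge3$, M.~Berger \cite{Ber} and P.~Gruber \cite{Gru} proved that ellipsoids are the only Euclidean tables with a convex caustic. Berger's theorem was extended to spaces of constant curvature in \cite{Glu20} and to pseudo-Euclidean spaces in \cite{Fie}. In all these works the reflection is a linear involution. By \cite{GM}, this is exactly what a non-Euclidean norm lacks. S.~Artstein-Avidan, D.~Florentin, Y.~Ostrover and D.~Rosen \cite{AFOR} pointed out that the non-existence of caustics in higher dimensions is unexplored for Minkowski billiards, and we know of no later result on it. We settle this problem near the boundary, with both the table and the norm arbitrary.

We first fix the definitions. Put $V=\R^n$. A {\it Minkowski billiard} is given by two convex bodies, the table $K\subset V$ and a body $T\subset V^*$. We always assume that they contain the origins in their interiors and have $C^\infty$ boundaries with positive definite second fundamental forms. No symmetry is assumed. The norm is the support function $F$ of $T$. A particle with momentum $p\in\partial T$ moves in the direction of the outer normal $v\in V$ of $T$ at $p$. When it reaches a point of $\partial K$ with outer normal $\xi\in V^*$, the momentum is replaced by the second common point of $\partial T$ and the line $p+\R\xi$. This defines the {\it billiard map}, a homeomorphism of the space of oriented lines meeting the interior of $K$.

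A {\it convex caustic} is a convex body $C\subset\operatorname{int}K$ such that the billiard map takes the set of oriented lines supporting $C$ onto itself\footnote{It is enough to ask ``into itself'', since this set is a closed connected topological manifold and the map is injective and continuous.}. We require neither smoothness nor strict convexity of $C$.

\begin{example}\label{ex:1}
If $T$ is an ellipsoid, the Minkowski billiard is the standard billiard in a suitable Euclidean structure. If $K$ is an ellipsoid as well, the confocal ellipsoids inside $K$ are caustics, and they fill a neighbourhood of $\partial K$.
\end{example}

Our main result says that there are no other examples.

\begin{theorem}\label{thm:main}
Let $n\ge3$. Suppose the Minkowski billiard $(K,T)$ has convex caustics $C_j$ with $\operatorname{dist}(C_j,\partial K)\to0$. Then $K$ and $T$ are ellipsoids.
\end{theorem}

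Here the distance is the minimal one, so it suffices that the caustics approach a single boundary point. In other words, apart from Example~\ref{ex:1}, every Minkowski billiard in dimension $n\ge3$ has a collar of the boundary that no convex caustic enters.

\begin{corollary}[Birkhoff's Conjecture for Minkowski billiards, $n\ge3$]
An inner neighbourhood of $\partial K$ is foliated by boundaries of convex caustics if and only if the billiard is linearly equivalent to the standard billiard in an ellipsoid.
\end{corollary}

We do not obtain the full analogue of the Berger--Gruber theorem. Whether a non-Euclidean norm can admit a caustic far from the boundary remains open.

Theorem~\ref{thm:main} will be deduced from an infinitesimal statement. Let $k$ be the support function of $K$. For $\xi\ne0$, the Hessian of $k$ at $\xi$ is positive definite on $V^*/\R\xi$. Its inverse $a_\xi$ is a quadratic form on $\xi^\perp\subset V$, namely the second fundamental form of $\partial K$ at $q=dk(\xi)$ with respect to the normal $\xi$. In the same way $F$ gives the second fundamental form $b_v$ of $\partial T$ at $p=dF(v)$, defined on $v^\perp\subset V^*$. We obtain two positive functions
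$$a(\xi,v)=a_\xi(v,v),\qquad b(\xi,v)=b_v(\xi,\xi)$$
on the manifold
$$\Fl=\{(\xi,v)\in V^*\times V\mid \xi\ne0,\ v\ne0,\ \xi\cdot v=0\}.$$
They are positively homogeneous of bidegrees $(1,2)$ and $(2,1)$. Up to positive scalings, $\Fl$ is the manifold $G$ of {\it glancing pairs} $(q,p)\in\partial K\times\partial T$, those for which the velocity is tangent to $\partial K$. The {\it glancing trajectories} are the orbits on $G$ of the system
\begin{equation}\label{eq:flow}
\dot q=v/a,\qquad \dot p=-\xi/b .
\end{equation}
Rescaling $\xi$ and $v$ changes only the time parameter. These orbits project to the geodesics of $\partial K$ in the metric $F$. By a {\it Joachimsthal integral} we mean a function
\begin{equation}\label{eq:J}
J=\rho(\xi)^3\,a/b^2
\end{equation}
which is constant on glancing trajectories, where $\rho$ is smooth, positive and positively homogeneous of degree one. In Example~\ref{ex:1}, the choice $\rho=|\xi|^2/k$ gives the classical integral of this name, cf.~\cite{AT}.

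\begin{theorem}\label{thm:int}
Let $n\ge3$. If $(K,T)$ has a Joachimsthal integral, then $K$ and $T$ are ellipsoids.
\end{theorem}

Berger's theorem and the theorem of \cite{GM} hold for germs of hypersurfaces. Ours do not.

\begin{example}\label{ex:2}
Take the unbounded strongly convex sets
\begin{gather*}
K=\{q_1,\dots,q_n>0,\ q_1\cdots q_n\ge1\},\\
T=\{p_1<0,\ p_2,\dots,p_n>0,\ |p_1\cdots p_n|\ge1\}.
\end{gather*}
The outer normals are $\xi_i=-1/q_i$ and $v_i=-1/p_i$. Hence both the free flight and the reflection shift all the numbers $\mu_i=q_ip_i$ by the same amount. Along the line $q+sv$ the product of the coordinates equals $\prod|\mu_i-s|$. Its maximum over $\mu_1<s<\min_{i>1}\mu_i$ depends only on the differences $\mu_i-\mu_j$. So all the hypersurfaces $q_1\cdots q_n=c>1$ are caustics, although for $n\ge3$ neither $\partial K$ nor $\partial T$ is a quadric. For these normals $a=b=\sum\xi_i^2v_i^2$.
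\end{example}

The last formula is not an accident. Let $\Or=\R[\xi,v]/(\xi\cdot v)$ be the ring of polynomial functions on $\Fl$. In the next theorem $\partial K$ and $\partial T$ may be arbitrary pieces of smooth strongly convex hypersurfaces.

\begin{theorem}\label{thm:loc}
Let $n\ge3$, and let a Joachimsthal integral exist on an open set $\Omega\subset\Fl$. Suppose that at some point of $\Omega$ the germs of $\partial K$ and $\partial T$ are not both quadrics. Then there is an irreducible $R\in\Or$ of bidegree $(2,2)$ such that
$$a=\Phi(\xi)\,R,\qquad b=\Psi(v)\,R$$
on a nonempty open subset of $\Omega$, for some functions $\Phi$ and $\Psi$.
\end{theorem}

In Section~\ref{sec:2} we show that the limiting profile of the caustics is a function $\rho$ as in \eqref{eq:J}, so that Theorem~\ref{thm:int} implies Theorem~\ref{thm:main}. Theorem~\ref{thm:loc} is proved in Section~\ref{sec:3}, by separating the variables $\xi$ and $v$. Compactness is used in Section~\ref{sec:4} to exclude the form $R$. There the cases $n=3$ and $n\ge4$ need different arguments. In the first case $R$ would produce a real plane cubic without real points. In the second it would produce a parallel cubic form on a sphere.

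\section{Proof that Theorem \ref{thm:int} implies Theorem \ref{thm:main}}\label{sec:2}

\subsection{An adiabatic invariant of short chords}

Let $f$ and $h$ be the gauge functions of $K$ and $T$. In this section we normalise $\xi=df(q)$, $v=dh(p)$, and consider near $G$ the functions
$$u=\xi\cdot v,\quad a=f''(v,v),\quad b=h''(\xi,\xi),\quad m=(f''v)\cdot(h''\xi).$$
On $G$ the functions $a,b$ are those of the Introduction. Put $w=a/b^2$.

The {\it depth} of a point $x\in K$ is $1-f(x)$. The depth $\delta(L)$ of a chord $L$ is the largest depth of its points. We identify an oriented chord with its initial point and momentum. The next proposition is the Minkowski form of the well-known adiabatic invariant of glancing orbits, cf.~\cite{Laz,Mel}.

\begin{proposition}\label{prop:adia}
Let $z_0,z_1\in G$ lie on one glancing trajectory, in either order, and let $L_j$ be chords tending to $z_0$. Then the billiard trajectory through $L_j$ contains a chord $L_j'$ such that
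$$L_j'\to z_1,\qquad \frac{\delta(L_j')^3\,w(z_1)}{\delta(L_j)^3\,w(z_0)}\to1 .$$
\end{proposition}

\begin{proof}
Start from $(q,p)\in\partial K\times\partial T$ with $u=-\varepsilon$, where $\varepsilon>0$ is small. All the estimates below are uniform.

Along the chord, $\dot q=v$, so $\dot f=u$, $\dot u=a$ and $\dot b=2m$. The chord ends when $u=\varepsilon_1$, where $\int_{-\varepsilon}^{\varepsilon_1}u\,du/a=0$. Write $\log a=\mathrm{const}+\kappa u+O(\varepsilon^2)$ on the chord. Then $\varepsilon_1=\varepsilon+\frac23\kappa\varepsilon^2+O(\varepsilon^3)$. Hence $\log(|u|^3/a)$ changes by $O(\varepsilon^2)$ between the ends. The flight takes the time $2\varepsilon/a+O(\varepsilon^2)$, so $\log b$ changes by $4m\varepsilon/(ab)+O(\varepsilon^2)$.

The reflection is the motion $\dot p=-\xi$ along a chord of $T$. There $\dot h=-u$, $\dot u=-b$ and $\dot a=-2m$. By the same computation, $\log(|u|^3/b)$ changes by $O(\varepsilon^2)$, and $\log a$ changes by $-4m\varepsilon/(ab)+O(\varepsilon^2)$.

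Put $I=|u|^3/(ab)$. One step of the billiard map thus changes $\log I$ by $O(\varepsilon^2)$, and it changes $(q,p)$ by $2\varepsilon(v/a,-\xi/b)+O(\varepsilon^2)$. Follow the trajectory, forwards or backwards, as long as the sum of the successive values of $\varepsilon$ stays below a given bound. Since $I$ is comparable with $\varepsilon^3$, induction shows that all these values are comparable with the first one, $\varepsilon_0$, and that $\log I$ changes by $O(\varepsilon_0)$ in total. The successive points form an Euler polygon of \eqref{eq:flow}, with errors $O(\varepsilon^2)$ per step. So they converge to the glancing trajectory as $\varepsilon_0\to0$.

Finally, $\delta=\frac{\varepsilon^2}{2a}(1+O(\varepsilon))$, and therefore $8\delta^3w=I^2(1+O(\varepsilon))$.
\end{proof}

\subsection{The limiting depth of the caustics gives a Joachimsthal integral}

Let $C$ be a convex caustic. The lines supporting $C$ divide the phase space into two components: the lines meeting $\operatorname{int}C$ and the lines missing $C$. Only the first is relatively compact, so the billiard map preserves each of them. Hence
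\begin{equation}\label{eq:star}
\text{if one chord of a trajectory meets $C$, then all its chords do.}
\end{equation}

\begin{proposition}\label{prop:rho}
Under the assumptions of Theorem~\ref{thm:main} there is a Joachimsthal integral.
\end{proposition}

\begin{proof}
Let $m_j>0$ be the least depth of a point of $C_j$, so $m_j\to0$. We use a lower relaxed limit, as in \cite{BP}. For $x\in\partial K$ put
$$\rho(x)=\inf\ \liminf_{i\to\infty}\frac{1-f(c_i)}{m_{j_i}}\ \in[1,\infty],$$
where the infimum is over all sequences $j_i\to\infty$ and $c_i\in C_{j_i}$ with $c_i\to x$. By compactness, $\rho=1$ at some point.

Let $z_0=(x_0,p_0)$ and $z_1=(x_1,p_1)$ lie on one glancing trajectory, and let $\rho(x_0)<\infty$. Take a sequence $c_i\to x_0$ as above. Through $c_i$ draw a chord $L_i$ tangent to the level set of $f$, so that $L_i\to z_0$. Its depth is $1-f(c_i)$. By \eqref{eq:star}, the chord $L_i'$ of Proposition~\ref{prop:adia} contains a point of $C_{j_i}$. This point tends to $x_1$ and has depth at most $\delta(L_i')$. Hence $\rho(x_1)^3w(z_1)\le\rho(x_0)^3w(z_0)$. Exchanging $z_0$ and $z_1$, we see that $\rho^3w$ is constant on each glancing trajectory, the value $\infty$ being allowed.

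It remains to show that $\rho$ is finite and smooth. The trajectories starting over a point $x_0$ satisfy $q(t)=x_0+tv/a+O(t^2)$, smoothly in the initial direction $v$. So the map $(t,v)\mapsto q(t)$ is a local diffeomorphism for small $t>0$. Given $x\in\partial K$, choose $x_0$ slightly before $x$ on a trajectory through $x$. Then near $x$ the function $\rho$ is $\rho(x_0)$ times a smooth positive function. The set $\{\rho<\infty\}$ is therefore open and closed, so it is all of $\partial K$, and $\rho$ is smooth. We regard $\rho$ as a function of $\xi=df(x)$ and extend it by homogeneity.
\end{proof}

\begin{remark}
Only \eqref{eq:star} was used. So Theorem~\ref{thm:main} holds for arbitrary nonempty compact sets $C_j\subset\operatorname{int}K$ with this property, convex or not.
\end{remark}

\section{Proof of Theorem \ref{thm:loc}}\label{sec:3}

Extend $a_\xi$ and $b_v$ smoothly to quadratic forms on $V$ and $V^*$. Along \eqref{eq:flow} we have $\dot\xi\equiv\partial_va/(2a)$ modulo $\xi$, and $\dot v\equiv-\partial_\xi b/(2b)$ modulo $v$. The vector field
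\begin{equation}\label{eq:X}
X=\frac{\partial_va}{a}\cdot\partial_\xi-\frac{\partial_\xi b}{b}\cdot\partial_v
\end{equation}
is tangent to $\Fl$, and $J$ has bidegree $(0,0)$. So $J$ is an integral if and only if $X\log J=0$. Multiplied by $a^2b^2$, this equation reads
\begin{equation}\label{eq:E}
b^2P+2a^2Q=3ab\;\partial_va\cdot\partial_\xi b\qquad\text{on }\Omega,
\end{equation}
where
$$P=\partial_va\cdot\partial_\xi a+3a\,\partial_va\cdot d\log\rho,\qquad Q=\partial_\xi b\cdot\partial_vb .$$

For fixed $v$, the function $Q$ is a cubic form on $v^\perp$. Modulo $b_v$, it is twice the derivative of the second fundamental form, that is, twice the affine cubic form of $\partial T$. The same holds for $P$ and $\partial K$. We use the theorem of Maschke, Pick and Berwald \cite{NS}: {\it a connected nondegenerate hypersurface of dimension at least two lies in a quadric if and only if its cubic form is everywhere divisible by its second fundamental form.}

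The ring $\Or$ and its complexification are factorial, because the form $\xi\cdot v$ has rank $2n\ge5$ \cite[Exercise II.6.5]{Har}. After inverting $v_n$, the ring $\Or$ becomes a polynomial ring in $\xi_1,\dots,\xi_{n-1}$. Taking resultants, we get the following fact, and its analogue with $\xi$ and $v$ exchanged. ``Generic'' means outside a proper algebraic subset.

\medskip
\noindent{\bf (A)} {\it For generic $v$, two given coprime elements of $\Or$ have coprime restrictions to $v^\perp$, and a given irreducible element has a nonzero squarefree restriction.}
\medskip

The forms $a_\xi$ and $b_v$ are irreducible over $\R$, since they are definite in at least two variables.

\subsection{Separation of variables}

Let $\mathcal A$ be the ring of polynomials in $\xi$ whose coefficients are smooth functions of $v$.

\begin{proposition}\label{prop:sep}
Let $\varphi_1,\dots,\varphi_r$ be smooth functions of $\xi$ which are linearly independent over $\R(\xi)$ on every nonempty open subset of their domain. If $c_i\in\mathcal A$ and $\sum c_i\varphi_i=0$ on an open subset of $\Fl$, then all $c_i$ vanish on this subset.
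\end{proposition}

\begin{proof}
Suppose not. Among the nontrivial relations of this kind, on all open subsets, take one with the fewest terms. Shrinking the subset to a product neighbourhood of a point $(\xi_0,v_0)$, we may assume that $c_1$ has no zeros.

The fields $Y=\xi_i\partial_{v_j}-\xi_j\partial_{v_i}$ are tangent to $\Fl$, preserve $\mathcal A$ and kill functions of $\xi$. The relation $\sum(c_1Yc_l-c_lYc_1)\varphi_l=0$ is shorter than the chosen one, so it is trivial. The fields $Y$ span the tangent spaces of the fibres $\xi=\mathrm{const}$. Hence each ratio $\psi=c_l/c_1$ depends on $\xi$ only. We show that $\psi$ is rational on a smaller open set, which contradicts the independence of the $\varphi_l$.

The function $\psi$ is rational, of degree at most some $N$, on each hyperplane $v^\perp$ with $v$ near $v_0$. Choose a basis of $V^*$ whose elements are close to a vector of $v_0^\perp$ not parallel to $\xi_0$. Every coordinate line passing near $\xi_0$ lies in one of these hyperplanes. So $\psi$ is rational of degree at most $N$ in each coordinate separately.

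That such a function is rational is classical, cf.~\cite[Chapter IX]{BoM}; here is the argument. Fix $2N+1$ values $t_i$ of the first coordinate, and let $x'$ denote the others. By induction, the functions $\psi(t_i,x')$ are rational on a smaller box. The linear system $A(t_i)=\psi(t_i,x')B(t_i)$, for polynomials $A,B$ of degree at most $N$, has a nonzero solution rational in $x'$. Every nonzero solution satisfies $A/B=\psi(\cdot,x')$, since a polynomial of degree at most $2N$ with $2N+1$ roots is zero.
\end{proof}

\subsection{Both second fundamental forms are multiples of one polynomial}

Suppose that $\partial T$ is not a quadric. Shrink $\Omega$ so that $b_v$ does not divide $Q(\cdot,v)$ at any of its points.

View $P$, $a^2$ and $a\,\partial_va$ as polynomials in $v$. Their coefficients are finitely many functions of $\xi$. Choose an open set $U$ in the projection of $\Omega$, and some of these functions $\varphi_1,\dots,\varphi_r$ which span all of them over $\R(\xi)$ on $U$, with $r$ as small as possible. By minimality, Proposition~\ref{prop:sep} applies to the $\varphi_i$. Restrict $\Omega$ to $U$. With a common denominator $d(\xi)$ we have
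$$d\,P=\sum\varphi_iP_i,\qquad d\,a^2=\sum\varphi_iW_i,\qquad d\,a\,\partial_va=\sum\varphi_iZ_i,$$
where $P_i,W_i,Z_i$ are polynomial in $(\xi,v)$. By \eqref{eq:E} and Proposition~\ref{prop:sep},
$$b^2P_i+2W_iQ=3b\,Z_i\cdot\partial_\xi b\qquad\text{on }\Omega .$$
For fixed $v$ this is an identity of polynomials on $v^\perp$. Therefore $b_v$ divides $W_i(\cdot,v)$, for all $i$ and all $v$ in an open set.

Some $W_i$ is nonzero in $\Or$. Factor one of its nonzero bihomogeneous components into irreducibles. For each $v$, the form $b_v$ divides one of the factors, and for each factor this is a closed condition on $v$. So, after shrinking $\Omega$, one irreducible bihomogeneous $R\in\Or$ satisfies
\begin{equation}\label{eq:div}
b_v\mid R(\cdot,v)\qquad\text{on }\Omega .
\end{equation}
In particular, $R$ has degree at least two in $\xi$. By (A), $R$ divides every $W_i$. Hence $R(\xi,\cdot)$ divides $a_\xi^2$ for generic $\xi\in U$. It is squarefree by (A). So either $R$ does not depend on $v$, or $R(\xi,\cdot)$ is proportional to $a_\xi$.

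The first case is impossible. Indeed, by \eqref{eq:div} we could write $R(\xi)=bH+(\xi\cdot v)L$ with $H,L\in\mathcal A$. Apply the operator $\partial_\xi b\cdot\partial_v$. It kills $R$, sends $b$ to $Q$, and sends $\xi\cdot v$ to $2b$. We get that $b_v$ divides $QH$ on $v^\perp$. But it does not divide $Q$, and for generic $v$ it does not divide $H$, since the restriction of $R$ is squarefree.

Thus $R$ is quadratic in $v$, and $a/R$ depends only on $\xi$. It follows that $\partial K$ is not a quadric over any open subset of $U$. Otherwise $a_\xi$ would be proportional to the restriction of a fixed quadratic form $g(v)$. Then $R$ would divide $g$ by (A), although $R$ depends on $\xi$.

We may therefore shrink $\Omega$ so that $a_\xi$ nowhere divides $P$. Repeat the argument with $K$ and $T$ exchanged, now separating the coefficients of $Q$, $b^2$ and $b\,\partial_\xi b$ in \eqref{eq:E}. We obtain an irreducible $R'$, quadratic in $\xi$, such that $b/R'$ depends only on $v$. By \eqref{eq:div} and (A), $R'$ is a constant multiple of $R$. So $R$ has bidegree $(2,2)$ and is as required.

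If it is $\partial K$ that is initially known not to be a quadric, we make the two steps in the opposite order. Theorem~\ref{thm:loc} is proved. \qed

\section{Proof of Theorem \ref{thm:int}}\label{sec:4}

Throughout this section we suppose that $(K,T)$ has a Joachimsthal integral and that $K,T$ are not both ellipsoids. We shall reach a contradiction.

\subsection{Reduction to a positive biquadratic form}\label{sec:41}

For a polynomial $R$ of bidegree $(2,2)$, let $R(\xi,\eta;v,w)$ be its polarisation. Define $R_v:V^*\to V$ and $R^\xi:V\to V^*$ by
$$\eta\cdot R_v\xi=R(\xi,\eta;v,v),\qquad R^\xi v\cdot w=R(\xi,\xi;v,w).$$

\begin{proposition}\label{prop:normal}
There are a polynomial $R$ of bidegree $(2,2)$, positive on $\Fl$ and irreducible in $\Or$, and smooth positive functions $\Phi(\xi)$, $\Theta(\xi)$, $\Psi(v)$, positively homogeneous of degree $-1$, such that on all of $\Fl$
\begin{gather}
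a=\Phi R,\qquad b=\Psi R,\label{eq:ab}\\
R(\xi,\xi;v,d\log\Theta)=0,\qquad R(\xi,d\log\Psi;v,v)=0.\label{eq:normal}
\end{gather}
No open piece of $\partial T$ is a quadric.
\end{proposition}

\begin{proof}
Take $R$ from Theorem~\ref{thm:loc}. The set of $v\ne0$ for which $R(\cdot,v)$ is a multiple of $b_v$, possibly zero, is closed. Let $U_T$ be its interior, and define $U_K$ similarly. Both are nonempty. As in Section~\ref{sec:3}, irreducibility of $R$ implies that $\partial T$ is nowhere a quadric over $U_T$, and $\partial K$ is nowhere a quadric over $U_K$.

So Theorem~\ref{thm:loc} applies to every open $\Omega$ lying over $U_T$. By (A), the polynomial it gives is a multiple of $R$, so the projection of $\Omega$ meets $U_K$. By closedness, $U_K$ contains every $\xi\ne0$ annihilating a vector of $U_T$. The same holds with $K$ and $T$ exchanged. Since $n\ge3$, any two vectors have a common nonzero annihilator. Hence $U_T$ and $U_K$ contain all nonzero vectors and covectors.

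Thus $R/a$ is a smooth function of $\xi$, and $R/b$ is a smooth function of $v$. If the first vanished at $\xi_0$, the second would vanish on $\xi_0^\perp$. As $\xi_0^\perp$ meets every $\xi^\perp$ nontrivially, $R$ would be zero. So $R$ has no zeros on $\Fl$, and we may assume that it is positive. This gives \eqref{eq:ab}.

Use \eqref{eq:ab} to extend $a$ and $b$. The field \eqref{eq:X} becomes $R^{-1}(\partial_vR\cdot\partial_\xi-\partial_\xi R\cdot\partial_v)$, and it kills $R$. Put $\Theta=(\rho^3\Phi)^{-1/2}$. Then $J^{-1}=\Theta^2\Psi^2R$, so
\begin{equation}\label{eq:M}
\partial_vR\cdot d\log\Theta=\partial_\xi R\cdot d\log\Psi\qquad\text{on }\Fl .
\end{equation}
Call this function $M$. The left side is linear in $v$ and the right side is linear in $\xi$.

It follows that $M$ is the restriction of a bilinear form. To see this, write $v=(y,1)$, $\xi=(x,-x\cdot y)$ and $M=x\cdot W(y)$. If $x\cdot e=0$, then $\xi$ is constant along the line $y+te$, so $x\cdot W''(e,e)=0$. Thus $W''(e,e)$ is parallel to $e$ for all $e$. This is the equation of projective vector fields. Its solutions $W=W_0+W_1y+(c\cdot y)y$ correspond to bilinear forms.

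Replace $R$ by $R+(\xi\cdot v)M$. This does not change $R$ on $\Fl$. By Euler's identity, it subtracts $M$ from both sides of \eqref{eq:M}. We obtain \eqref{eq:normal}.
\end{proof}

From now on we fix this $R$, and we allow complex arguments in algebraic identities. A complex factor of $R$ depending on $\xi$ alone, or on $v$ alone, would give a real one. Hence:

\medskip
\noindent{\bf (B)} {\it The set of complex $\xi$ for which $R(\xi,\cdot)$ vanishes on $\xi^\perp$ has codimension at least two. The same holds with $\xi$ and $v$ exchanged.}
\medskip

We now write down the Codazzi equations of the two hypersurfaces. Normalise the outer normal $v(p)$ of $\partial T$ by $\Psi(v)=1$. For $\eta\in v^\perp$, the vectors $dv(\eta)$ and $R_v\eta$ have the same pairing with $v^\perp$, by \eqref{eq:ab}. Both are annihilated by $d\log\Psi$, by \eqref{eq:normal}. So
\begin{equation}\label{eq:dv}
dv(\eta)=R_v\eta .
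\end{equation}
Differentiate this in a parametrisation of $\partial T$. Symmetry of second derivatives gives
\begin{equation}\label{eq:CT}
R(\xi,\zeta;v,R_v\eta)=R(\eta,\zeta;v,R_v\xi),\qquad \xi,\eta\in v^\perp,\ \zeta\in V^* .
\end{equation}

On $\partial K$ normalise $\Theta(\xi)=1$, and put
$$\chi=\log(\Phi/\Theta),\qquad \ell(\xi,v)=R^\xi v\cdot d\chi .$$
In the same way $d\xi(w)=e^\chi R^\xi w$. Differentiating, we get for $v,w\in\xi^\perp$
\begin{multline}\label{eq:CK}
2R(\xi,R^\xi w;v,v)-2R(\xi,R^\xi v;v,w)\\
=\ell(\xi,v)R(\xi,\xi;v,w)-\ell(\xi,w)R(\xi,\xi;v,v).
\end{multline}

We also need the traces of these equations. In the chart $v=(y,1)$, identify a covector $\alpha$ at $y$ with $(\alpha,-\alpha\cdot y)\in v^\perp$. The form $R(\cdot,v)$ on $v^\perp$ becomes a symmetric polynomial matrix $r(y)$. We have $\det r=D_T(y,1)$, where $D_T(v)=v\cdot\operatorname{adj}(R_v)v$ is a form of degree $2n$, positive at real points.

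The Hessian of $F(y,1)$ is $(\Psi r)^{-1}$. Its cofactor matrix $\Psi^{2-n}D_T^{-1}r$ is divergence free. Further, $d\log\Psi=\nabla\log\Psi-e_n^*$, where $\nabla$ is the differential in the chart and $e_n^*$ is the last coordinate covector. With \eqref{eq:normal}, this gives
\begin{equation}\label{eq:trT}
r\nabla\log(\Psi^{n-2}D_T)=\dv r,\qquad r\nabla\log\Psi=s,
\end{equation}
where $s$ is the polynomial vector field defined by $s\cdot\alpha=R(\alpha,e_n^*;v,v)$.

In the chart $\xi=(x,1)$ we have the analogous objects $r$, $D_K$ and $s\cdot\alpha=R(\xi,\xi;\alpha,e_n)$, and
\begin{equation}\label{eq:trK}
r\nabla\log(\Phi^{n-2}D_K)=\dv r,\qquad r\nabla\log\Theta=s .
\end{equation}
This holds in every real chart. So $d\log\Phi$, $d\log\Theta$ and $d\chi$ are rational, with poles only on $D_K=0$.

\begin{proposition}\label{prop:ker}
Let $\gamma$ be an irreducible complex factor of $D_T$. If $\gamma(v)=0$, then $d\gamma(v)$ lies in the kernel of the form $R(\cdot,v)$ on $v^\perp$.
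\end{proposition}

\begin{proof}
By \eqref{eq:trT}, the field $r\nabla\log D_T$ is polynomial. Hence $r\nabla\gamma=0$ on $\gamma=0$.
\end{proof}

A condition of this form is known in the theory of polynomial diffusion operators as the boundary equation \cite{BOZ}.

\subsection{Proof of Theorem \ref{thm:int} for $n=3$}

We work in the chart $\xi=(x_1,x_2,1)$. The function $\sigma=\Theta/(\Phi D_K)$ is homogeneous of degree $-6$, and by \eqref{eq:trK}
\begin{equation}\label{eq:sigma}
r\nabla\log\sigma=s-\dv r .
\end{equation}
We compute the residues of $d\log\sigma$ along the components of the sextic $D_K=0$. This sextic has no real points. In particular, it contains no line.

Let $\Gamma=\{\gamma=0\}$ be an irreducible component. By (B), $r$ has rank one at its generic point. Call $\Gamma$ {\it characteristic} if $r\nabla\gamma=0$ on $\Gamma$.

Only characteristic components carry poles. Indeed, let $d\log\sigma=\alpha/\gamma^j$ with $j\ge1$ and $\alpha\ne0$ on $\Gamma$. Closedness implies that $\alpha$ is proportional to $d\gamma$ on $\Gamma$, and \eqref{eq:sigma} implies that $r\alpha=0$ there.

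Let $\Gamma$ be characteristic. Parametrise it by $\xi(t)$ near a generic point, and let $v(t)=\nabla\gamma\in\xi(t)^\perp$. Then
$$\xi\cdot v=\xi'\cdot v=\xi\cdot v'=0,\qquad \omega:=\xi'\cdot v'\ne0,$$
the inequality because $\Gamma$ is not a line. By assumption $R^\xi v=\kappa_K\xi$ for some function $\kappa_K$. In particular $R(\xi,v)=0$. Differentiating this gives $R(\xi,\xi';v,v)=0$. So $\xi$ and $\xi'$ annihilate $R_v\xi$, and $R_v\xi=\kappa_Tv$ for some function $\kappa_T$.

\begin{proposition}\label{prop:res}
If $\kappa_T\not\equiv\kappa_K$, then $d\log\sigma$ has a simple pole along $\Gamma$ with residue $-2$. If $\kappa_T\equiv\kappa_K$, then $\gamma^2$ divides $D_K$.
\end{proposition}

\begin{proof}
Put
$$B_T=R(\xi',\xi';v,v),\quad B_K=R(\xi,\xi;v',v'),\quad B=R(\xi,\xi';v,v').$$
Differentiate $R_v\xi=\kappa_Tv$ and $R^\xi v=\kappa_K\xi$, and pair the results with $\xi'$ and $v'$ respectively:
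$$B_T+2B=\kappa_T\omega,\qquad B_K+2B=\kappa_K\omega .$$
By (B), $B_T\ne0$. The vector $R_v\xi'$ is annihilated by $\xi$, so it equals $(B_T/\omega)v'$ modulo $v$. Now \eqref{eq:CT} with $\eta=\zeta=\xi'$ gives $BB_T/\omega=\kappa_TB_T$. Hence
$$B=\kappa_T\omega,\qquad B_K=(\kappa_K-2\kappa_T)\omega .$$

Write $r\nabla\gamma=\gamma Y$. Extend $v=\nabla\gamma$ off $\Gamma$, keeping $\xi\cdot v=0$, and differentiate $r(\nabla\gamma,\nabla\gamma)=R(\xi,v)$ in a direction $\nu$ with $\nu\cdot v=1$. Since $\xi\cdot\partial_\nu v=-1$, we find
\begin{equation}\label{eq:Y}
Y\cdot\nabla\gamma=2(\kappa_T-\kappa_K)\qquad\text{on }\Gamma .
\end{equation}
As $r$ has rank one on $\Gamma$ and $r\nabla\gamma=O(\gamma)$, the determinant of $r$ has a simple zero along $\Gamma$ if and only if $\kappa_T\not\equiv\kappa_K$.

On $\Gamma$ we have $r=(B_K/\omega^2)\,\xi'\otimes\xi'$, and the Hessian of $\gamma$ takes the value $\omega$ on $\xi'$. Therefore
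$$\dv r\cdot\nabla\gamma=\dv(\gamma Y)-\sum r^{ij}\partial_i\partial_j\gamma
=2(\kappa_T-\kappa_K)-\frac{B_K}{\omega}=4\kappa_T-3\kappa_K .$$
Also $s\cdot\nabla\gamma=R^\xi v\cdot e_3=\kappa_K$. Pairing \eqref{eq:sigma} with $\nabla\gamma$, we obtain
$$\gamma\,Y\cdot\nabla\log\sigma=4(\kappa_K-\kappa_T)\qquad\text{on }\Gamma .$$
If $\kappa_T\not\equiv\kappa_K$, the pole is at most simple by \eqref{eq:sigma}. Comparing with \eqref{eq:Y}, we see that the residue is $-2$.
\end{proof}

\begin{proposition}\label{prop:double}
The case $\kappa_T\equiv\kappa_K$ does not occur.
\end{proposition}

\begin{proof}
A multiple component of a real sextic without real points is a real conic. Choose a Euclidean structure with $\Gamma=\{|\xi|^2=0\}$, where $|\cdot|^2$ is extended complex bilinearly, and identify $V$ with $V^*$.

For $\xi\in\Gamma$, the forms $R(\xi,\cdot)$ and $|v|^2$ on $\xi^\perp$ both have $\xi$ in the kernel. So their ratio is a regular function of degree two on the cone over $\Gamma$, that is, a quadratic form $g_1(\xi)$. Hence
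$$R=g_1(\xi)|v|^2+|\xi|^2g_2(v)\qquad\text{in }\Or ,$$
with real quadratic forms $g_1,g_2$. Adding a multiple of $\xi\cdot v$ to $R$ does not change $\kappa_T-\kappa_K$. At $v=\xi\in\Gamma$ this difference thus equals $g_2(\xi)-g_1(\xi)$. So $g_1-g_2$ is a multiple of $|\cdot|^2$, and we can arrange that $g_1=g_2=g$. Since $\xi\perp v$, this means that
$$R=E(\xi\times v),\qquad E=(\operatorname{tr}g)|\cdot|^2-g .$$
The form $E$ is positive definite. It is not scalar, because $|\xi|^2|v|^2$ is reducible.

Let $v$ be a generic point of the conic $v\cdot E^{-1}v=0$, so $|v|^2\ne0$. The map $\xi\mapsto\xi\times v$ is an automorphism of $v^\perp$. The restriction of $E$ to $v^\perp$ has kernel spanned by $\eta=E^{-1}v$. So this conic is a component of $D_T=0$. By Proposition~\ref{prop:ker}, the nonzero vector $\eta\times v$ is parallel to $\eta$. Therefore $|\eta|^2=0$. Thus $v\cdot E^{-2}v$ vanishes on the conic, and $E$ is scalar, a contradiction.
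\end{proof}

Restrict $d\log\sigma$ to a generic affine line in $\C^3$. Since $\sigma$ has degree $-6$, the sum of the finite residues is $-6$. By Propositions~\ref{prop:res} and \ref{prop:double}, the union of the characteristic components has degree three. This union is invariant under complex conjugation, so it is a real cubic curve, and it has a real point. But $D_K$ is positive at real points. This contradiction proves Theorem~\ref{thm:int} for $n=3$. \qed

\subsection{Proof of Theorem \ref{thm:int} in dimension $n\ge4$}

We work on $\partial T$, with the normal $v$ normalised by $\Psi(v)=1$ and with the Riemannian metric $\ip\xi\eta=R(\xi,\eta;v,v)$. Let $\nabla$ now denote its Levi-Civita connection, and let $D$ be the flat derivative.

Put $Z=d\log\Psi$ and $\hat\xi=R_v\xi=dv(\xi)$. Then $Z\cdot v=-1$ and $Z\cdot\hat\xi=0$. By \eqref{eq:CT}, the tensors
$$A(\xi,\eta,\zeta)=R(\xi,\eta;v,\hat\zeta),\qquad \tau(\xi,\eta)=R(Z,\xi;v,\hat\eta)$$
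are symmetric. We write $A(\xi,\eta)$ for the tangent vector dual to $A(\xi,\eta,\cdot)$.

In the connection induced by the transversal field $Z$, the derivative of the metric is $2A$. So $2A$ is the cubic form of $\partial T$. By Proposition~\ref{prop:normal}, the traceless part $A_0$ of $A$ is nonzero on a dense open set. Moreover,
\begin{align*}
D_\theta\xi&=\nabla_\theta\xi-A(\theta,\xi)+\ip\theta\xi Z,\\
D_\theta\hat\xi&=R_v\bigl(\nabla_\theta\xi+A(\theta,\xi)\bigr)+S(\theta,\xi)v .
\end{align*}
The second formula follows from the first by duality. Pairing $D_\theta(R_v\xi)$ with $Z$ gives $S=-2\tau-R(Z,Z;v,v)\ip\cdot\cdot$. Differentiating $A(\xi,\xi,\eta)=R(\xi,\xi;v,\hat\eta)$, we obtain
\begin{multline}\label{eq:F}
(\nabla_\theta A)(\xi,\xi,\eta)=R(\xi,\xi;\hat\theta,\hat\eta)+\ip{A(\xi,\xi)}{A(\theta,\eta)}-2\ip{A(\xi,\theta)}{A(\xi,\eta)}\\
+2\ip\xi\theta\tau(\xi,\eta)+\ip\xi\xi S(\theta,\eta).
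\end{multline}

All the terms on the right, except the one with $\tau$, are symmetric in $\theta$ and $\eta$. Hence the quartic form $U(\xi)=(\nabla_\xi A)(\xi,\xi,\xi)$ on a tangent space has the differential
\begin{equation}\label{eq:U}
d_\xi U(\theta)=4(\nabla_\theta A)(\xi,\xi,\xi)-6\ip\xi\theta\tau(\xi,\xi)+6\ip\xi\xi\tau(\xi,\theta).
\end{equation}

Next we rewrite the Codazzi equation of $\partial K$ in these terms. Let $\ip\xi\theta=0$ and take $w=\hat\theta$ in \eqref{eq:CK}. We have
$$R(\xi,R^\xi\hat\theta;v,v)=R(\xi,\xi;\hat\theta,\hat\xi),\qquad R^\xi v=A(\xi,\xi)-\ip\xi\xi Z .$$
Combining \eqref{eq:CK} with \eqref{eq:F} for $\eta=\xi$, we get, whenever $\ip\xi\theta=0$,
\begin{equation}\label{eq:K}
(\nabla_\theta A)(\xi,\xi,\xi)=\tfrac12\ell(\xi,v)A(\xi,\xi,\theta)
-\ip\xi\xi\Bigl(3\tau(\xi,\theta)+\tfrac12\ell(\xi,\hat\theta)\Bigr).
\end{equation}

\begin{proposition}\label{prop:ell}
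The function $\ell$ vanishes identically on $\Fl$.
\end{proposition}

\begin{proof}
Suppose it does not.

\smallskip
\noindent{\it Step 1: the cubic form is a cube modulo the metric.}
At a point of $\partial T$ consider the complex null cone $N=\{\ip\xi\xi=0\}$. It is irreducible and normal, since $n-1\ge3$. The function $\ell$ is linear in $v$ and rational in $\xi$, so its numerator and denominator are coprime to $R$. By (A), there is an open subset of $\partial T$ on which $\ell$ is finite and nonzero at generic points of $N$, and $A_0\ne0$. We work on this subset.

Put $\mathsf A(\xi)=A(\xi,\xi,\xi)$. The vectors $\theta$ orthogonal to $\xi\in N$ are those tangent to $N$. So \eqref{eq:U} and \eqref{eq:K} give $dU=\frac23\ell\,d\mathsf A$ on $N$. Taking $\theta=\xi$, we get $U=\frac12\ell\mathsf A$. Hence $3\mathsf A\,d\ell=\ell\,d\mathsf A$, and $\ell^3/\mathsf A$ is a nonzero real constant on $N$.

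By normality, $\ell$ is a linear form on $N$. Consequently
\begin{equation}\label{eq:cube}
A(\xi,\xi,\xi)=\beta(\xi)^3+3\ip\xi\xi\,\epsilon(\xi)
\end{equation}
for real $1$-forms $\beta\ne0$ and $\epsilon$, and $\ell=c\beta$ on $N$ for some number $c$. These forms are smooth, since the map sending $\beta\neq0$ to the traceless part of $\beta^3$ is an embedding.

Substituting \eqref{eq:cube} into \eqref{eq:K} gives $(\nabla_\theta\beta)(\xi)=\frac c6\beta(\theta)\beta(\xi)$ for $\xi\in N$ and $\ip\xi\theta=0$. An operator for which all null vectors are eigenvectors is scalar. So $\nabla\beta-\frac c6\beta\otimes\beta$ is proportional to the metric. In particular, $d\beta=0$.

\smallskip
\noindent{\it Step 2: the locus where $R$ vanishes identically.}
Let $\mathcal B$ be the complex projective variety of those $\xi$ for which $R(\xi,\cdot)$ vanishes on $\xi^\perp$. It is defined over $\R$ and has no real points. We claim that
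\begin{equation}\label{eq:B}
\mathcal B\cap v^\perp=\{\xi\mid \ip\xi\xi=0,\ \beta(\xi)=0\}.
\end{equation}

If $\xi$ lies in the left side, then $\ip\xi\xi=0$. So $\hat\xi\in\xi^\perp$ and $\beta(\xi)^3=R(\xi,\xi;v,\hat\xi)=0$.

Conversely, let $\xi$ lie in the right side. The space $\xi^\perp$ is spanned by $v$ and the vectors $\hat\theta$ with $\ip\xi\theta=0$. For such $\theta$, formula \eqref{eq:cube} gives
$$A(\xi,\xi)=2\epsilon(\xi)\xi,\qquad A(\xi,\theta)=\epsilon(\xi)\theta+\epsilon(\theta)\xi,\qquad(\nabla_\theta A)(\xi,\xi,\theta)=0 .$$
Hence $R(\xi,\xi;v,\hat\theta)=0$. In \eqref{eq:F} with $\eta=\theta$, the two terms quadratic in $A$ are $\pm2\epsilon(\xi)^2\ip\theta\theta$, and they cancel. So $R(\xi,\xi;\hat\theta,\hat\theta)=0$. Since also $R(\xi,\xi;v,v)=0$, this proves \eqref{eq:B}.

By \eqref{eq:B}, the variety $\mathcal B$ has codimension two, and the union $\mathcal B_0$ of its components of maximal dimension has degree two.

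Suppose $\mathcal B_0$ is reducible. Then it consists of two conjugate linear subspaces. They are disjoint, since there are no real points, and so $n=4$. They are the eigenspaces of a complex structure on $V^*$. By \eqref{eq:B}, $\ker\beta$ is the field of complex tangent lines of $\partial T$. On a strongly convex hypersurface in $\C^2$ this field is a contact structure, which contradicts $d\beta=0$.

So $\mathcal B_0$ is irreducible of degree two. It is therefore a quadric in a real hyperplane:
$$\mathcal B_0=\{\xi\cdot e=0,\ H(\xi)=0\},$$
where $e\in V$ and the quadratic form $H$ is positive definite on $e^\perp$.

\smallskip
\noindent{\it Step 3: $R$ is reducible.}
The equations $\xi\cdot v=\xi\cdot e=H(\xi)=0$ define a reduced irreducible complete intersection, on which $R$ vanishes. Hence
$$R=H(\xi)g(v)+(\xi\cdot e)\,R_1(\xi,v)\qquad\text{in }\Or,$$
where $g$ is a quadratic form and $R_1$ is linear in $\xi$. Every real $v\ne0$ is annihilated by some real nonzero $\xi\in e^\perp$. So $g$ is positive definite.

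On the quadric $g=0$, the form $R(\cdot,v)$ on $v^\perp$ is the product of the linear forms $\xi\cdot e$ and $R_1$. Its rank is at most $2<n-1$, so $g$ divides $D_T$. By Proposition~\ref{prop:ker}, $\eta=dg(v)$ lies in its kernel:
$$(\eta\cdot e)R_1(\xi,v)+(\xi\cdot e)R_1(\eta,v)=0\qquad\text{for all }\xi\in v^\perp .$$
At a generic point of the quadric, $\eta\cdot e\ne0$. Taking $\xi=\eta$ gives $R_1(\eta,v)=0$, and then $R_1(\cdot,v)=0$ on $v^\perp$. So $R(\cdot,v)$ vanishes on $v^\perp$ along the hypersurface $g=0$. This contradicts (B).
\end{proof}

By Proposition~\ref{prop:ell}, \eqref{eq:U} and \eqref{eq:K}, the quartic form $U+3\ip\xi\xi\tau(\xi,\xi)$ is constant on the unit sphere of each tangent space. Write it as $c\ip\xi\xi^2$. Substituting this back into \eqref{eq:U}, we get for all $\xi$ and $\theta$
$$(\nabla_\theta A)(\xi,\xi,\xi)=\ip\xi\xi\bigl(c\ip\xi\theta-3\tau(\xi,\theta)\bigr).$$
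The right side is divisible by the metric, so $\nabla A_0=0$. Thus the sphere $\partial T$ carries a Riemannian metric with a nonzero parallel cubic form.

This is impossible. The holonomy group preserves a nonzero odd function, so it is not transitive on the unit sphere of a tangent space. It is irreducible by de Rham's theorem, since a sphere is not a product. The Berger--Simons theorem \cite{Sim} says that an irreducible Riemannian manifold with non-transitive holonomy is locally symmetric of rank at least two. Being compact and simply connected, $\partial T$ is then a symmetric space of such rank.

The geodesic symmetry at a point $p$ has $p$ as an isolated fixed point, and it fixes at least four points of a maximal flat torus through $p$. On the other hand, by Smith's theorem \cite[Chapter III]{Bre} the fixed set of an involution of a sphere is a homology sphere modulo two. If it has an isolated point, it consists of exactly two points. This contradiction proves Theorem~\ref{thm:int} for $n\ge4$, and with it Theorem~\ref{thm:main}. \qed

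\end{document}
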